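\documentclass[reqno]{amsart}
\usepackage{amssymb}

\newcommand{\g}{\mathfrak g}
\newcommand{\lt}{\mathfrak t}
\newcommand{\lc}{\mathfrak c}
\newcommand{\lie}{\mathfrak l}
\newcommand{\esix}{\mathfrak e_6}
\newcommand{\slie}{\mathfrak{sl}}
\newcommand{\C}{\mathcal C}
\newcommand{\Lat}{\mathcal L}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\ot}{\otimes}

\DeclareMathOperator{\ed}{ed}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PGO}{PGO}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\HSpin}{HSpin}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
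\newtheorem{cor}[prop]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\title[Essential dimension of $E_8$]{The essential dimension of $E_8$
at the primes $2$ and $3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, in characteristic $0$, the split group $E_8$ has
essential dimension $72$ at the prime $2$ and $22$ at the prime $3$.
These were the two primes at which the value was unknown. The half-spin
group $\HSpin_{16}$ also has essential dimension $72$ at $2$. At this
prime the proof rests on triality and on a transfer theorem: a degree
$16$ algebra with orthogonal involution which has trivial discriminant
and a split Clifford component becomes, over an extension of odd degree,
the transfer of a degree $8$ algebra with involution of trivial
discriminant.
\end{abstract}

\maketitle

The essential dimension $\ed(\Gamma)$ of an algebraic group $\Gamma$
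counts the parameters needed to define its torsors. Allowing field
extensions of degree prime to $p$ gives the essential dimension at $p$,
written $\ed(\Gamma;p)$. Computing these numbers for the split simple
groups is a basic problem of the subject, surveyed in~\cite{Rei}
and~\cite{Mer}. One knows that $\ed(E_8;5)=3$, and that $\ed(E_8;p)=0$
for $p>5$. At the two other primes, Reichstein--Youssin~\cite{RY} and
MacDonald~\cite{Mac} obtained
\[9\leq\ed(E_8;2)\leq120,\qquad 5\leq\ed(E_8;3)\leq73.\]
More recently, Ofek~\cite{Of} raised the lower bounds by comparing a
group with the centralizers of its finite abelian subgroups. (His bounds
are $56$ and $13$; we quote these figures from memory and do not use
them.)

A related gap occurs among the half-spin groups. The essential dimension
of $\HSpin_n$ is known for all $n\geq20$ divisible by $4$,
by~\cite{BRV} and~\cite{GG}. The argument breaks down for $n=16$, where
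the half-spin representation is not generically free.

Here we determine $\ed(E_8;2)$, $\ed(E_8;3)$ and $\ed(\HSpin_{16};2)$.
Masquelein, Qu\'eguiner-Mathieu and
Tignol~\cite{MQT} gave a new proof of a theorem of Izhboldin and Karpenko~\cite{IK}, which
writes certain $8$-dimensional quadratic forms as transfers from a
quadratic \'etale extension. They recognize a transfer from a
decomposition of one component of its Clifford algebra, and use triality
to exchange that component with the form. We prove an analogue of that theorem in twice
the dimension. A general half-spinor provides, over an extension of odd
degree, a decomposition $128=64+64$ of the half-spin representation, and
hence a transfer (Thm.~\ref{red.thm} and Cor.~\ref{transfer.cor}).
Triality then allows us to count exactly the parameters of such a
transfer (Prop.~\ref{H.prop}). The same plan works at the prime $3$, with
four root systems $A_2$ in place of two root systems $D_4$. That no
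parameter is lost in passing to $E_8$ is an instance of Ofek's
comparison, for which we include a proof (Prop.~\ref{lower.prop}).

\section{Notations and statement of the theorems}

The base field $k$ has characteristic $0$, and all other fields contain
it. The letter $p$ stands for $2$ or $3$. Our references are~\cite{KMRT}
for algebras with involution and~\cite{Rei,Mer} for essential dimension.

Let $\Gamma$ be a linear algebraic $k$-group and $\xi\in H^1(F,\Gamma)$.
Then $\ed(\xi)$ is the least transcendence degree over $k$ of a subfield
of $F$ to which $\xi$ descends, and $\ed(\xi;p)$ is the minimum of
$\ed(\xi_{F'})$ over the finite extensions $F'/F$ of degree prime to $p$.
Taking maxima over all $F$ and $\xi$ defines $\ed(\Gamma)$ and
$\ed(\Gamma;p)$. We use three standard facts.
\begin{enumerate}
\item[(E1)] If $W$ is a generically free representation of $\Gamma$,
then $\ed(\Gamma;p)\leq\ed(\Gamma)\leq\dim W-\dim\Gamma$.
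\item[(E2)] If every $\Gamma$-torsor reduces to a subgroup $\Gamma'$ over
some extension of degree prime to $p$, then
$\ed(\Gamma;p)\leq\ed(\Gamma';p)$.
\item[(E3)] Replacing $k$ by its algebraic closure does not increase
$\ed(\Gamma;p)$.
\end{enumerate}

We describe $E_8$ by gluing root lattices. Let $\Psi$ be the root system
$D_4+D_4$ if $p=2$, and $4A_2$ if $p=3$, with roots of squared length $2$.
Let $Q\subset P$ be its root and weight lattices. We define a subgroup
$\C\simeq(\Z/p)^2$ of $P/Q$ as follows.

For $p=2$, we have $P/Q=\{0,\mathsf v,\mathsf s,\mathsf c\}^2$, where
$\mathsf v,\mathsf s,\mathsf c$ are the classes of the weights of the
vector and half-spin representations of $\Spin_8$. We put
\[\C=\{(0,0),(\mathsf v,\mathsf v),(\mathsf s,\mathsf s),
(\mathsf c,\mathsf c)\}.\]
For $p=3$, we have $P/Q=(\Z/3)^4$, where $1$ is the class of the weights
of the standard representation of $\SL_3$. We put
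\[\C=\{(a,b,a+b,a-b)\ :\ a,b\in\Z/3\}.\]
In this case every nonzero element of $\C$ has exactly one zero
coordinate.

The inverse image $\Lambda\subset P$ of $\C$ is an even unimodular lattice
of rank $8$, hence the root lattice of $E_8$. Let $G$ be the split group
of type $E_8$, with split maximal torus $T$ of character group $\Lambda$
and Lie algebra $\g$. Recall that $G=\Aut(\g)$. We denote by
$A\simeq\mu_p^2$ the subgroup of $T$ with character group $\Lambda/Q=\C$,
and by
\[H=C_G(A)\]
its centralizer. The action of $A$ gives a grading
$\g=\bigoplus_{\chi\in\C}\g_\chi$, where $\g_0$ is the Lie algebra of $H$.
The identity component $H^\circ$ is semisimple, with root system $\Psi$
and center $A$. Let $\widetilde H$ be its simply connected cover. For
$\chi\neq0$, the weights of $\g_\chi$ are the shortest vectors in the
class $\chi$, so we have:
\[\begin{array}{c|c|c|c|c}
p&\widetilde H&\dim H&\g_\chi\quad(\chi\neq0)&\dim\g_\chi\\ \hline
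2&\Spin_8\times\Spin_8&56&8\ot8&64\\
3&\SL_3^4&32&3\ot3\ot3&27
\end{array}\]
Here $8$ and $3$ denote irreducible representations of those dimensions
of the factors where $\chi$ has a nonzero coordinate.

Over a field containing a primitive $p$th root of unity $\omega$, we fix
generators $y,z$ of $A$ and put
\[G_z=C_G(z),\qquad V=\{x\in\g\ :\ zx=\omega x\}.\]
The group $G_z$ is connected because $G$ is simply connected. It acts on
$V$, and $H$ is the centralizer of $y$ in $G_z$. For $p=2$ we take $z$ in
the kernel of $(\mathsf v,\mathsf v)$. Then $G_z=\HSpin_{16}$, and
\begin{equation}\label{half.eq}
V=\g_{(\mathsf s,\mathsf s)}\oplus\g_{(\mathsf c,\mathsf c)}
\end{equation}
is its half-spin representation. This decomposition is the counterpart,
for representations, of the formula for the Clifford algebra of a
transfer in~\cite[Prop.~2.1]{MQT}. For $p=3$, each nontrivial element of
$A$ has fixed algebra $\g_0\oplus\g_\chi\oplus\g_{-\chi}$ for some
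$\chi\neq0$. This algebra has type $E_6+A_2$, the summand $A_2$ sitting
at the zero coordinate of $\chi$.

Our structural result is the following reduction theorem.

\begin{thm}\label{red.thm}
Every $G$-torsor over a field $F$ reduces to $H$ over a finite extension
of $F$ of degree prime to $p$. For $p=2$, the same holds for every
$\HSpin_{16}$-torsor.
\end{thm}

It is proven in \S\ref{red.sec}, together with its translation in terms
of transfers:

\begin{cor}\label{transfer.cor}
Let $(B,\sigma)$ be a degree $16$ central simple $F$-algebra with
orthogonal involution, which has trivial discriminant and a split
Clifford component. Over some extension $M/F$ of odd degree, $B_M$
contains a quadratic \'etale $M$-algebra $L$ of symmetric elements, such
that the centralizer of $L$ has degree $8$ over $L$ and the restriction
of $\sigma$ to it has trivial discriminant.

In particular, every $16$-dimensional form in $I^3F$ becomes, over an
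extension of odd degree, the transfer $\tr_\star(\psi)$ of an
$8$-dimensional form $\psi$ of trivial discriminant over a quadratic
\'etale algebra.
\end{cor}

The main application is:

\begin{thm}\label{main.thm}
Over any field of characteristic $0$, the split groups $E_8$ and
$\HSpin_{16}$ satisfy
\[\ed(E_8;2)=\ed(\HSpin_{16};2)=72\qquad\mbox{and}\qquad\ed(E_8;3)=22.\]
\end{thm}

By Theorem~\ref{red.thm} and (E2), we have $\ed(G;p)\leq\ed(H;p)$. For
$p=2$, since $H\subset\HSpin_{16}\subset G$, we even have
\[\ed(G;2)\leq\ed(\HSpin_{16};2)\leq\ed(H;2).\]
We show in \S\ref{H.sec} that $\ed(H;p)$ is $72$ for $p=2$ and $22$ for
$p=3$, over every base field $k$. We show in \S\ref{lower.sec} that
$\ed(G;p)\geq\ed(H;p)$ when $k$ is algebraically closed. In view of (E3),
these two statements prove Theorem~\ref{main.thm}.

\section{Stabilizer of a general vector}

In this section $k$ is algebraically closed. We study the action of $G_z$
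on $V$ by Vinberg's method of Cartan subspaces~\cite{Vi}. For $p=2$, the
stabilizer of a general vector is computed in this way
in~\cite[Thm.~1.2]{GG}. We also need the conjugacy classes of its
elements.

For $p=3$, let $\chi\in\C$ be the character with $\chi(y)=1$ and
$\chi(z)=\omega$. Let $R\subset H$ be the image of the factor $\SL_3$ of
$\widetilde H$ at the zero coordinate of $\chi$. The center of this factor
injects into $A$, since no coordinate vanishes identically on $\C$, and
it is killed by $\chi$. So $R\simeq\SL_3$ has center $\langle y\rangle$.

\begin{prop}\label{stab.prop}
There is a dense constructible subset $V^\circ\subset V$ with the
following properties.

(i) For $p=2$, the stabilizers in $G_z$ of the vectors of $V^\circ$ are
conjugate to one group $S\simeq(\Z/2)^8$. This group does not contain $z$,
and exactly $135$ of its elements are conjugate to $y$ in $G_z$.

(ii) For $p=3$, the identity components of these stabilizers are
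conjugate to $R$, and $V^\circ$ meets $\g_\chi$.
\end{prop}

\begin{proof}
In both cases we find a subspace $\lc\subset V$ and a dense open subset
$\lc^\circ\subset\lc$ such that every $v\in\lc^\circ$ is semisimple, with
centralizer $\g^v$ satisfying $\g^v\cap V=\lc$. Taking the
$\omega$-eigenspace of $z$ in $\g=\g^v\oplus[\g,v]$ then gives
$V=\lc\oplus[\g^z,v]$, where $\g^z$ is the Lie algebra of $G_z$. Thus the
map $G_z\times\lc^\circ\to V$ has surjective differential at $(1,v)$, and
its image $V^\circ$ is dense.

Let $p=2$. We identify $T[2]$ with $\Lambda/2\Lambda$, endowed with the
quadratic form $\frac12(x,x)\bmod2$. This space has $120$ nonsingular
vectors, which are the classes of the roots, and $135$ nonzero singular
vectors. The Weyl group maps onto its orthogonal group
(see~\cite[VI, \S4, Ex.~1]{Bou}). A nonsingular vector has fixed algebra
$E_7+A_1$, of dimension $136$. The elements $y$, $z$, $yz$ have fixed
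algebras of dimension $56+64=120$, so they are singular. It follows that
the involutions of $G$ with fixed algebra of dimension $120$ form one
conjugacy class, which meets each maximal torus in $135$ elements. We
call these involutions \emph{singular}.

The Chevalley involution of $\g$ is singular. Hence $z$ acts by inversion
on some maximal torus $T'$. Let $\lc$ be the Lie algebra of $T'$, and
$\lc^\circ$ its set of regular elements. The centralizer in $G$ of
$v\in\lc^\circ$ is $T'$. So $\g^v=\lc$, and the stabilizer of $v$ in $G_z$
is $S=T'[2]$, which does not contain $z$.

Let $t$ be one of the $135$ singular involutions in $S$. Writing $t=u^2$
with $u\in T'$, we see that $tz=uzu^{-1}$ is singular too. As $G_z$ is
connected, we may conjugate $t$ into $T$ by an element of $G_z$. Then
$(z,t)$ and $(z,y)$ are bases of totally singular planes in
$\Lambda/2\Lambda$. By Witt's theorem, some element of the Weyl group takes
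the first to the second. Any lift of it to $G$ lies in $G_z$ and
conjugates $t$ to $y$. The other elements of $S$ are not singular, and
(i) follows.

Now let $p=3$. The fixed algebra of $y$ is $\esix\oplus\slie_3$, where
$\slie_3$ is the Lie algebra of $R$, and
\begin{equation}\label{e6.eq}
\g=\esix\oplus\slie_3\oplus(27\ot3)\oplus(27\ot3)^*.
\end{equation}
The element $z$ acts on $\esix=\slie_3^3\oplus\g_\chi\oplus\g_{-\chi}$ as
an inner automorphism of order $3$, with fixed algebra of dimension $24$.
By Kac's classification~\cite[Thm.~8.6]{Kac}, such an automorphism is
unique up to conjugacy in $\Aut(\esix)$: the other inner automorphisms of
order $3$ have fixed algebras of dimension $28$, $30$, $36$ or $46$. On the
other hand, let $\pi\in\SL_3$ be a permutation matrix of order $3$. Then
$(\pi,\pi,\pi)\in\SL_3^3$ preserves the standard Cartan subalgebra of
$\esix$ and fixes no nonzero vector in it. So it permutes the $72$ roots
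freely, and its fixed algebra has dimension $24$. Consequently $z$, too,
preserves a Cartan subalgebra $\lt'$ of $\esix$ in which it fixes no
nonzero vector.

Put $\lc=\lt'\cap V\subset\g_\chi$. A nonzero weight of $\lt'$ which
vanished on $\lc$ would be an eigenvector of $z$ whose eigenvalue is a
primitive cube root of unity. This is impossible, since $z$ preserves the
rational span of the roots. So there is a dense open subset
$\lc^\circ\subset\lc$ on which no nonzero weight of $\lt'$ in $\g$ vanishes.
The representation $27$ has no zero weight, so~\eqref{e6.eq} gives
$\g^v=\lt'\oplus\slie_3$ for $v\in\lc^\circ$. Therefore $\g^v\cap V=\lc$ and
$\g^v\cap\g^z=\slie_3$, which proves (ii).
\end{proof}

\section{Proof of the reduction theorem}\label{red.sec}

We may adjoin $\omega$ to $F$, as this is an extension of degree prime to
$p$. Recall that a $\Gamma$-torsor reduces to a subgroup $\Gamma'$ exactly
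when the corresponding twisted form of $\Gamma/\Gamma'$ has a rational
point~\cite[I.5.4]{Se}.

Every twisted form of $G$ has a maximal torus over $F$, so every
$G$-torsor reduces to $N_G(T)$. The index of $N_{G_z}(T)$ in $N_G(T)$ is
\[[W(E_8):W(D_8)]=135\quad\mbox{or}\quad[W(E_8):W(E_6+A_2)]=2240,\]
according as $p=2$ or $3$. It is prime to $p$. Hence the twisted form of
the finite scheme $N_G(T)/N_{G_z}(T)$ has a point of degree prime to $p$,
over whose residue field the torsor reduces to $G_z$. We are left with
reducing a $G_z$-torsor $\xi$ to $H$.

The twist ${}_\xi V$ is a vector space over the infinite field $F$, so its
rational points are dense. We may thus choose $v\in{}_\xi V$ which, over
an algebraic closure $\overline F$, lies in the set $V^\circ$ of
Proposition~\ref{stab.prop}. Its stabilizer $S_v$ is an $F$-subgroup of
${}_\xi G_z$. For $p=2$, let $Y$ be the set of $G_z$-conjugates of $y$ in
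$S_v(\overline F)$; it has $135$ elements. For $p=3$, let $Y$ be the set of
$G_z$-conjugates of $y$ in the center of $S_v^\circ(\overline F)$; it has
one or two elements. In both cases $Y$ is a Galois-stable subset of the
twisted conjugacy class ${}_\xi(G_z/H)$ of $y$, and $|Y|$ is prime to $p$.
Some Galois orbit in $Y$ therefore has cardinality prime to $p$. It is a
closed point of ${}_\xi(G_z/H)$ of degree prime to $p$, and
Theorem~\ref{red.thm} follows.\qed

\medskip
For the corollary, and again in the next section, we need the components
of $H$.

\begin{lem}\label{comp.lem}
For $p=3$, the group $H$ is connected. For $p=2$, it has two components,
and the nontrivial one contains a lift of the element of the Weyl group
which switches the two summands $D_4$.
\end{lem}

\begin{proof}
Each component contains an element which normalizes $T$ and preserves a
fixed basis of $\Psi$. Since $\Psi$ has rank $8$ and
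$W(E_8)=\Aut(\Lambda)$, this identifies $H/H^\circ$ with the group of
automorphisms of the Dynkin diagram of $\Psi$ which fix $\C$ pointwise.
For $p=3$, the diagram automorphisms act faithfully on $P/Q$ as signed
permutations. The linear forms $a$, $b$, $a+b$, $a-b$ are pairwise
nonproportional, so only the identity fixes $\C$ pointwise. For $p=2$, the
diagram automorphisms form the group $(S_3\times S_3)\rtimes\Z/2$, where
$S_3$ permutes $\mathsf v,\mathsf s,\mathsf c$. Only the identity and the
switch fix the diagonal $\C$ pointwise.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{transfer.cor}]
A numbering of the two Clifford components makes $(B,\sigma)$ a
$\PGO^+_{16}$-torsor. The obstruction to lifting it to $\HSpin_{16}$ is the
Brauer class of one of the components (see~\cite[\S29.F, \S31.A]{KMRT}).
With a suitable numbering, it therefore lifts. By
Theorem~\ref{red.thm}, it comes from an $H$-torsor over an extension $M$
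of odd degree.

By Lemma~\ref{comp.lem}, the image of $H$ in $\PGO_{16}^+$ is that of
$(\SO_8\times\SO_8)\rtimes\Z/2$, where $\Z/2$ switches two orthogonal
copies of the split $8$-dimensional space. This group preserves the
subalgebra $k\times k$ spanned by the two orthogonal projections. It acts
on the centralizer $M_8(k)\times M_8(k)$ of this subalgebra through
$(\PGO_8^+\times\PGO_8^+)\rtimes\Z/2$. Twisting yields the algebra $L$,
together with a $\PGO_8^+$-torsor over $L$ whose algebra with involution
is the centralizer of $L$. So this centralizer has trivial discriminant.

If $(B,\sigma)$ is adjoint to a form $\phi\in I^3F$, the underlying space
of $\phi_M$ is a free $L$-module of rank $8$ on which $L$ acts by
self-adjoint maps. Hence $\phi_M=\tr_\star(\psi)$ for a form $\psi$ on
this module, and the centralizer of $L$ is adjoint to $\psi$.
\end{proof}

\section{Essential dimension of the centralizer}\label{H.sec}

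We use the following lower bound, which comes from the work of
Brosnan--Reichstein--Vistoli~\cite{BRV} and
Karpenko--Merkurjev~\cite{KM}; see~\cite[\S4]{Rei}.
\begin{enumerate}
\item[(E4)] Let $\Gamma$ be a linear algebraic group with a central
subgroup $C\simeq\mu_p^r$. Let $N$ be a power of $p$ which divides the
dimension of every representation of $\Gamma$ on which $C$ acts through a
nontrivial character. Then $\ed(\Gamma;p)\geq rN-\dim\Gamma$.
\end{enumerate}
It was applied to other groups defined by codes in~\cite{CR}. For the
group $H$ it is sharp.

\begin{prop}\label{H.prop}
We have $\ed(H;p)=\ed(H)=72$ for $p=2$, and $\ed(H;p)=\ed(H)=22$ for
$p=3$.
\end{prop}

\begin{proof}
Put $N=64$ if $p=2$ and $N=27$ if $p=3$, so that the stated value is
$2N-\dim H$. By (E1), the upper bound results from the next lemma.

\begin{lem}\label{free.lem}
For a suitable basis $\chi,\chi'$ of $\C$, the group $H$ acts generically
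freely on $\g_\chi\oplus\g_{\chi'}$.
\end{lem}

\begin{proof}[Proof of Lemma~\ref{free.lem}]
We may suppose $k$ algebraically closed. The vectors with trivial
stabilizer form a constructible set, and it suffices to show that this
set is dense.

For $p=2$, we take the representation $V$ of~\eqref{half.eq} and argue as
in~\cite[\S4]{GG}. Let $\lc^\circ$ and $S$ be as in the proof of
Proposition~\ref{stab.prop}. The group $G_z$ is almost simple with center
$\{1,z\}$, and $z\notin S$. So the conjugacy class of an element $t\neq1$
of $S$ generates $G_z$, and is not contained in $H$. Hence
$H\cap gSg^{-1}=1$ for all $g$ in a dense open subset of $G_z$. For such
$g$ and for $v\in\lc^\circ$, the vector $gv$ has trivial stabilizer in $H$.
These vectors are dense in $V$.

For $p=3$, take $\chi$ as in Proposition~\ref{stab.prop} and complete it to
a basis $\chi,\chi'$. These two elements vanish at different coordinates.
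After renumbering the factors of $\widetilde H=\SL_3^4$, we have
\[\g_\chi=U_1\ot U_2\ot U_3,\qquad\g_{\chi'}=U'_1\ot U'_2\ot U'_4,\]
where $U_i$ and $U_i'$ are irreducible $3$-dimensional representations of
the $i$th factor. By Proposition~\ref{stab.prop}(ii), some vector of
$\g_\chi$ has finite stabilizer in the product of the first three factors.
So a general $v\in\g_\chi$ has a finite stabilizer $\Sigma$ in this
product, and it defines an injection $U_3^*\to U_1\ot U_2$. Fix such a $v$.
A general $v'\in\g_{\chi'}$ defines an injection
$(U'_4)^*\to U_1'\ot U_2'$. As $\Sigma$ is finite, the only elements of
$\Sigma$ which preserve its image are those acting as scalars on
$U_1'\ot U_2'$.

Suppose $(g_1,g_2,g_3,g_4)\in\widetilde H$ fixes $(v,v')$. Then
$(g_1,g_2,g_3)\in\Sigma$, and $g_1\ot g_2$ is a scalar on $U_1'\ot U_2'$.
So $g_1$ and $g_2$ are scalars, and the two injections show that $g_3$ and
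$g_4$ are scalars. Since $H$ is connected (Lemma~\ref{comp.lem}), the
stabilizer of $(v,v')$ in $H$ is contained in $A$. It is killed by $\chi$
and $\chi'$, so it is trivial.
\end{proof}

For the lower bound, we apply (E4) to the central subgroup $A$ of $H$.
Consider a representation of $H$ on which $A$ acts through some
$\chi\neq0$. Its irreducible constituents under $\widetilde H$ are tensor
products of representations of the simple factors, and the weights of the
$i$th tensor factor lie in the class $\chi_i$.

A representation of $\SL_3$ with weights in a nonzero class has no zero
weight. The subgroup of order $3$ of the Weyl group then permutes its
weights freely, so its dimension is divisible by $3$. A representation of
$\Spin_8$ with weights in $\mathsf s$ or $\mathsf c$ has all its weights in
$(\frac12+\Z)^4$. The eight even sign changes permute them freely, so its
dimension is divisible by $8$. By triality, the same is true for the class
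$\mathsf v$. As $\chi$ has two nonzero coordinates for $p=2$ and three for
$p=3$, every constituent has dimension divisible by $N$. Thus
$\ed(H;p)\geq2N-\dim H$.
\end{proof}

\section{Proof of the lower bound for $E_8$}\label{lower.sec}

The base field $k$ is now algebraically closed. The following proposition
completes the proof of Theorem~\ref{main.thm}. The inequality between a
group and such a centralizer, and the idea of obtaining it from the loop
torsors of Gille and Pianzola~\cite{GP}, are due to Ofek~\cite{Of}. We
give a direct argument for our case.

\begin{prop}\label{lower.prop}
We have $\ed(G;p)\geq\ed(H;p)$.
\end{prop}

Choose an embedding $H\subset\GL_n$. Let $X=\GL_n/H$ and $K=k(X)$, and let
$\eta$ be a cocycle representing the generic fiber of $\GL_n\to X$. It is
standard that $\ed(\eta;p)=\ed(H;p)$, and that every $H$-torsor over a field
is the fiber at a point of any prescribed dense open subset of $X$
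(see~\cite{Mer}). Twisting $\g$ by $\eta$ gives a graded Lie algebra
$\lie=\bigoplus_{\chi\in\C}\lie_\chi$ over $K$.

\begin{lem}\label{nil.lem}
Let $K'/K$ be a finite extension of degree prime to $p$, and let
$\chi\in\C$. If $e\in\lie_\chi\ot K'$ is nonzero, then $\ad e$ is not
nilpotent on $\lie\ot K'$.
\end{lem}

\begin{proof}
Suppose that $\ad e$ is nilpotent, and complete $e$ to an
$\slie_2$-triple $(e,h,f)$. The degree $0$ component of $h$ is
$h_0=[e,f_{-\chi}]$, and $[h_0,e]=2e$. By Morozov's
lemma~\cite[VIII, \S11.2]{Bou}, the pair $(e,h_0)$ extends to an
$\slie_2$-triple. The eigenspaces of $\ad h_0$ therefore form a nontrivial
$A$-stable $\Z$-grading of $\lie\ot K'$. So the twisted group ${}_\eta H$
contains $\Gm$ over $K'$.

This subgroup spreads out over a finite \'etale cover, of degree
$[K':K]$, of a dense open subset of $X$. Each fiber of the cover has a
point of degree prime to $p$. Hence the twist of $H$ by \emph{any}
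$H$-torsor over a field contains $\Gm$ over some extension of degree prime
to $p$. We give a counterexample over $k(x_1,x_2,x_3)$.

For $p=2$, the $3$-fold Pfister form $\phi$ with slots $x_1,x_2,x_3$ comes
from a $\Spin_8$-torsor. Two copies of this torsor give a twist of $H$
whose identity component is isogenous to
$\Spin(\phi)\times\Spin(\phi)$. By Springer's theorem, it stays
anisotropic over extensions of odd degree.

For $p=3$, consider the degree $3$ symbol division algebras
\[D_1=(x_1,x_2),\quad D_2=(x_1,x_3),\quad D_3=(x_1,x_2x_3),\quad
D_4=(x_1,x_2/x_3).\]
They define a torsor under $H/A=\PGL_3^4$. For all $a,b\in\Z/3$ we have
\[a[D_1]+b[D_2]+(a+b)[D_3]+(a-b)[D_4]=0.\]
So the obstruction in the second cohomology group of $A$ vanishes, and
the torsor lifts to $H$. The twisted group is isogenous to
$\prod_i\SL_1(D_i)$, which stays anisotropic over extensions of degree
prime to $3$.
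\end{proof}

\begin{proof}[Proof of Proposition~\ref{lower.prop}]
Let $F=K((t_1))((t_2))$, with its henselian valuation $\nu$ of value group
$\Z^2$ and residue field $K$. The algebraic closure $\overline F$ is
generated by $\overline K$ and the roots of $t_1$ and $t_2$. Let $\Oc$ be
its valuation ring, with residue field $\overline K$. Since $k$ contains
all roots of unity, we have
\[\Gal(F)=I\times\Gal(K),\]
where the inertia group $I\simeq\widehat\Z^2$ fixes $\overline K$, and
$\Gal(K)$ fixes a chosen compatible system of roots of $t_1$ and $t_2$.
Fix a continuous surjection $\kappa\colon I\to A(k)$. As $A$ is central in
$H$, the formula
\[c(i,\sigma)=\kappa(i)\eta(\sigma)\]
defines a cocycle with values in $H(\overline K)$. Let $\xi$ be its class
in $H^1(F,G)$. Suppose that $F'/F$ has degree prime to $p$ and that
$\xi_{F'}$ descends to a subfield $F_0$. We must show that
$\trdeg_kF_0\geq\ed(\eta;p)$.

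We first reduce to the case $F'=F$. The group $I'=I\cap\Gal(F')$ has
index $m$ prime to $p$ in $I$. The image of $\Gal(F')$ in $\Gal(K)$ is a
subgroup $\Gal(K')$ of index prime to $p$, and $\Gal(F')/I'$ is the graph
of a homomorphism $\Gal(K')\to I/I'$. If $\Gal(K'')$ is the kernel of this
homomorphism, then $\Gal(F')$ contains $mI\times\Gal(K'')$. So we may
enlarge $F'$ to $K''((t_1^{1/m}))((t_2^{1/m}))$. Here $[K'':K]$ is prime to
$p$, and $\kappa(mI)=A(k)$. After renaming, we may therefore assume
$F'=F$. By Lemma~\ref{nil.lem}, $\lie$ still has no nonzero homogeneous
nilpotent element, and it suffices to prove that
$\trdeg_kF_0\geq\ed(\eta)$.

We may also replace $F_0$ by its algebraic closure in $F$. Then $F_0$ is
henselian and $\Gal(F)\to\Gal(F_0)$ is onto. By a theorem of Chernousov,
Gille and Reichstein~\cite[Thm.~1.1]{CGR}, there is a finite subgroup of
$G(k)$ to which every $G$-torsor over an extension of $k$ reduces. So $\xi$
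is represented by a continuous homomorphism $\rho\colon\Gal(F)\to G(k)$
with finite image, which factors through $\Gal(F_0)$. Choose
$\gamma\in G(\overline F)$ such that
\begin{equation}\label{cob.eq}
\rho(\sigma)=\gamma^{-1}c(\sigma)\sigma(\gamma)\qquad
\mbox{for all }\sigma\in\Gal(F).
\end{equation}

\begin{lem}\label{int.lem}
The element $\gamma$ belongs to $G(\Oc)$.
\end{lem}

\begin{proof}[Proof of Lemma~\ref{int.lem}]
Put $\Lat=\g\ot_k\Oc=\lie\ot_K\Oc$. Since $G$ is closed in $\SL(\g)$, it is
enough to show that $\gamma\Lat\subset\Lat$. Let $\Gal(F)$ act on
$\g\ot\overline F$ by $\sigma*x=c(\sigma)\sigma(x)$. By~\eqref{cob.eq},
this action preserves $\gamma\Lat$. Its fixed points form the space
\[E=\bigoplus_{\chi\in\C}\tau_\chi\,(\lie_\chi\ot_KF),\]
where $\tau_\chi$ is a monomial in $t_1^{1/p},t_2^{1/p}$ on which $I$ acts
through $(\chi\circ\kappa)^{-1}$. Because $\kappa$ is onto, the values
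$\nu(\tau_\chi)$ are distinct modulo $\Z^2$.

Let $x\in E$ be nonzero, and let $\lambda\in\overline F$ satisfy
$\lambda x\in\gamma\Lat$. We claim that $\lambda x\in\Lat$. Write $x$ in a
homogeneous basis of $\lie$. The least value of its coordinates is
attained in only one degree $\chi$. So there is a monomial $\mu$ such that
$\mu x$ lies in $\Lat$ and reduces to a nonzero element of $\lie_\chi$. This
element is not nilpotent, hence $\ad(\mu x)$ has an eigenvalue in
$\Oc^\times$. On the other hand, $\ad(\lambda x)$ preserves $\gamma\Lat$, so
its eigenvalues lie in $\Oc$. Thus $\lambda/\mu\in\Oc$, which proves the
claim.

Now let $w\in\gamma\Lat$. Choose a finite Galois extension
$F_1=K_1F(t_1^{1/d},t_2^{1/d})$ of $F$, with $K_1/K$ finite Galois, such
that $\Gal(F_1)$ fixes $w$ for the action $*$. It has an $F$-basis $(b_j)$
formed by the products of a $K$-basis of $K_1$ with monomials. The dual
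basis $(b_j')$ for the trace has the same shape, with the inverse
monomials, so that $\nu(b'_j)=-\nu(b_j)$. Put
\[x_j=\sum_{\sigma\in\Gal(F_1/F)}\sigma(b_j)\,(\sigma*w)\in E.\]
The sum $\sum_jb_j'\sigma(b_j)$ is $1$ for $\sigma=1$ and $0$ otherwise, so
$w=\sum_jb_j'x_j$. Since $b_j'\sigma(b_j)\in\Oc$, each $b_j'x_j$ lies in
$\gamma\Lat$, hence in $\Lat$ by the claim. Therefore $w\in\Lat$.
\end{proof}

Reducing~\eqref{cob.eq} modulo the maximal ideal of $\Oc$, we may now
assume $\gamma\in G(\overline K)$. For $i\in I$, the relation becomes
$\rho(i)=\gamma^{-1}\kappa(i)\gamma$. The elements of $G$ which conjugate
$\kappa$ to $\rho|_I$ thus form a nonempty $k$-variety, which has a
$k$-point. After conjugating $\rho$ by an element of $G(k)$ and modifying
$\gamma$ accordingly, we have $\rho|_I=\kappa$. Then $\gamma$ centralizes
$A$, that is, $\gamma\in H(\overline K)$. By~\eqref{cob.eq}, the restriction
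of $\rho$ to $\Gal(K)$ takes its values in $H(k)$ and is cohomologous to
$\eta$ in $H$.

We finish by descending this restriction. Let $K_0\subset K$ be the residue
field of $F_0$. Choose $s_1,\dots,s_r\in F_0^\times$ whose values form a basis
of $\nu(F_0^\times)\subset\Z^2$. Write $s_j=u_jm_j\varepsilon_j$, where
$u_j\in K^\times$, $m_j$ is a monomial in $t_1,t_2$, and $\varepsilon_j\in F$
is a unit with residue $1$. Let $K_2$ be the algebraic closure of
$K_0(u_1,\dots,u_r)$ in $K$. By Abhyankar's inequality,
\[\trdeg_kK_2\leq\trdeg_kK_0+r\leq\trdeg_kF_0.\]
Let $\sigma$ be in the kernel of the surjection $\Gal(K)\to\Gal(K_2)$. It
acts trivially on $\overline{K_0}$, hence on the maximal unramified
extension of $F_0$. It fixes all roots of $u_j$ and of $m_j$, and the roots
of $\varepsilon_j$ lie in $F$ by Hensel's lemma. So it fixes all roots of
the $s_j$. As the residue characteristic is $0$, these roots generate
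$\overline{F_0}$ over the maximal unramified extension. Hence $\sigma$ is
trivial on $\overline{F_0}$, and $\rho(\sigma)=1$.

Thus $\rho|_{\Gal(K)}$ factors through $\Gal(K_2)$. The class of $\eta$
descends to $K_2$, and $\ed(\eta)\leq\trdeg_kF_0$.
\end{proof}

\begin{remark}
Theorem~\ref{red.thm} does not follow from a Sylow argument in the Weyl
group alone. The index of $N_H(T)$ in $N_G(T)$ is $9450$ for $p=2$ and
$537600$ for $p=3$, and so is divisible by $p$. The general vector of
Proposition~\ref{stab.prop} removes this last factor $p$. In
Corollary~\ref{transfer.cor}, it is what makes the discriminant trivial.

Theorem~\ref{main.thm} gives $\ed(E_8)\geq72$ and $\ed(\HSpin_{16})\geq72$,
but it does not determine these absolute essential dimensions. If the
extension of odd degree in the second assertion of Theorem~\ref{red.thm}
could be avoided, Proposition~\ref{H.prop} would give
$\ed(\HSpin_{16})=72$. We do not know whether it can.
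\end{remark}

\end{document}
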